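\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Every eigenvalue of an independent matrix sum concentrates\\ at the Gaussian scale, with applications to graph inference}
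\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under Gaussian noise $E$, each ordered eigenvalue of a Hermitian matrix $M+E$ is subgaussian with variance proxy $\sigma_*^2=\sup_{\|u\|=1}\Var\langle Eu,u\rangle$. We prove the same bound, with asymptotically optimal constant, when $E$ is an arbitrary sum of independent bounded random matrices. The only correction is a Bernstein term, proportional to the size of one summand and polylogarithmic in the dimension. The bound does not depend on the index of the eigenvalue, on the rank or eigengaps of $M$, or on the size of $\|E\|$. In particular, the entire ordered spectrum of any inhomogeneous random graph lies within $O(\log^{5/2}n)$ of a deterministic sequence. We apply this to hypothesis testing and change-point detection with an unknown baseline model.
\end{abstract}

\section{Introduction}\label{sec:intro}

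\subsection{Overview}
A spectral statistic of a random graph is useful for inference only to the extent that its fluctuations are understood. For a signal matrix $M$ observed with noise $E$, Weyl's inequality confines each eigenvalue of $M+E$ to an interval of radius $\|E\|$. In a dense graph on $n$ vertices this radius has order $\sqrt n$. Cape, Tang and Priebe \cite{CTP} used the Kato--Temple inequality to replace it by a logarithmic quantity, for a bounded number of large eigenvalues that are well separated from the others. O'Rourke, Vu and Wang \cite{OVW} obtained related bounds for signals of low rank. In both works the deviation is governed by the fluctuations of individual bilinear forms in $E$, which are typically far smaller than $\|E\|$.

We ask whether the same is true of the fluctuations of \emph{every} eigenvalue, for every signal and for general noise. Gaussian noise suggests what the answer should be. Write $\lambda_k$ for the $k$th largest eigenvalue and define the \emph{weak variance}
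\begin{equation}\label{eq:weak}
\sigma_*^2:=\sup_{\|u\|=1}\Var\langle Eu,u\rangle .
\end{equation}
If the entries of $E$ are jointly Gaussian, then $\lambda_k(M+E)$ is a $\sigma_*$-Lipschitz function of independent standard normal variables. Hence, by \cite[Theorem 5.6]{BLM},
\begin{equation}\label{eq:gauss}
\Prob\big[|\lambda_k(M+E)-\E\lambda_k(M+E)|>\sigma_*\sqrt{2t}\,\big]\le 2e^{-t}.
\end{equation}
This argument is unavailable for discrete noise, under which Lipschitz functions need not concentrate. The usual remedy is convexity, but $\lambda_k$ is neither convex nor concave for $1<k<n$.

Our main result, Theorem \ref{thm:main}, shows that \eqref{eq:gauss} nevertheless persists. If $E$ is any sum of independent centered matrices of norm at most $R$, then \eqref{eq:gauss} holds with the threshold
\[
(1+\epsilon)\,\sigma_*\sqrt{2t}+C_\epsilon R\,\log^{3/2}(3n)\,\big(t+\log(3n)\big).
\]
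Nothing else is assumed about $M$, about $k$, or about the summands.

\subsection{Inhomogeneous random graphs and independent matrix sums}
For symmetric matrices with independent bounded entries, Alon, Krivelevich and Vu \cite{AKV} showed that $\lambda_k$ fluctuates on a scale of at most $k$. Meckes \cite{Meckes} reduced this to $\sqrt k$ and pointed out the contrast with the Gaussian case. In the bulk of the spectrum, neither bound improves on Weyl's inequality combined with norm estimates such as \cite{Oliveira,LuPeng}. Rigidity theorems \cite{EYY,EKS} are much more precise, but they require mean-field conditions on the variances and regularity of the limiting density.

For general independent sums, the inequalities known to us contain a power of $\E\|E\|$ or of $\sigma:=\|\E E^2\|^{1/2}$, even when $k=1$. Talagrand's inequality \cite{Talagrand,Bousquet,KleinRio} has a variance proxy of order $\sigma_*^2+R\,\E\|E\|$. A term of the same kind appears in Tropp's recent comparison theorem for extreme eigenvalues \cite{Tropp26}. Brailovskaya and van Handel \cite{BvH} compare the spectrum, as a set, with that of a Gaussian matrix, with error $\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt$ for $t\gtrsim\log n$. Comparison with a free model \cite{BBvH} costs a further $(v\sigma)^{1/2}\log^{3/4}n$, where $v^2$ is the norm of the covariance matrix of the entries. The ratios $\sigma/\sigma_*$ and $v/\sigma_*$ can both be powers of $n$.

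These comparison theorems also locate the spectrum, whereas Theorem \ref{thm:main} concerns fluctuations about the mean. For that question it removes $k$, $\sigma$, $v$ and $\E\|E\|$ altogether.

\subsection{Organization}
Section \ref{sec:setup} fixes the model and records three standard inequalities. Section \ref{sec:results} states the results and examines their sharpness. Section \ref{sec:app} turns to inference. The proofs are in Section \ref{sec:appendix}.

\section{Setup and notation}\label{sec:setup}
For a matrix, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\tr}$ are the spectral, Frobenius and trace norms. Eigenvalues are listed in decreasing order, and a scalar added to a matrix stands for that multiple of the identity. A \emph{density matrix} is a positive semidefinite matrix of trace one. The letter $C$ denotes universal constants, which may change from line to line. Throughout,
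\[
L:=\log(3n)>1 .
\]
We write $A\sim\mathbb G(n,P)$ if $A$ is symmetric with independent entries $A_{ab}\sim\mathrm{Bernoulli}(P_{ab})$ for $a\le b$. The maximum expected degree is $\Delta:=\max_a\sum_bP_{ab}$.

\begin{definition}\label{def:model}
An \emph{independent sum with parameters $(\sigma_*,R)$} is an $n\times n$ random matrix
\[
X=M+E,\qquad E=\sum_{i=1}^N Z_i,
\]
where $M$ is deterministic and Hermitian, the $Z_i$ are independent and Hermitian with $\E Z_i=0$ and $\|Z_i\|\le R$, and $\sigma_*$ is given by \eqref{eq:weak}.
\end{definition}

For Hermitian $\omega$, put $q_i(\omega):=\E(\tr\omega Z_i)^2$. The Hermitian matrices with $\|\omega\|_{\tr}\le1$ form the convex hull of the matrices $\pm uu^*$ with $\|u\|=1$. Therefore
\begin{equation}\label{eq:q}
\sum_iq_i(\omega)\le\sigma_*^2\quad\text{whenever }\|\omega\|_{\tr}\le1,
\qquad\text{and}\qquad \sum_i\E\|Z_i\|^2\le2n^2\sigma_*^2 .
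\end{equation}
The second bound follows by applying the first to the real and imaginary parts of each entry. For real matrices, the supremum in \eqref{eq:weak} may be restricted to real vectors.

\begin{lemma}[Matrix Bernstein inequality; \cite{Tropp12}, Theorem 1.4]\label{lem:bern}
Let $Y_i$ be independent centered Hermitian $n\times n$ matrices with $\|Y_i\|\le b$ and $\|\sum_i\E Y_i^2\|\le V$. Then $\Prob[\|\sum_iY_i\|\ge x]\le2n\exp(-x^2/(2V+2bx/3))$. Consequently, for $p\ge L$,
\[
\Big\|\,\big\|\textstyle\sum_iY_i\big\|\,\Big\|_{L^p}\le C\big(\sqrt{pV}+pb\big).
\]
\end{lemma}

\begin{lemma}[Symmetrization and contraction; \cite{LT}, Lemma 6.3 and Theorem 4.12]\label{lem:contr}
Let $Y_i$ be independent, bounded, symmetrically distributed Hermitian matrices. For $p\ge1$,
\[
\Big\|\sup_{\|u\|=1}\sum_i|\langle Y_iu,u\rangle|\Big\|_{L^p}
\le\sup_{\|u\|=1}\sum_i\E|\langle Y_iu,u\rangle|+4\Big\|\,\big\|\textstyle\sum_iY_i\big\|\,\Big\|_{L^p}.
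\]
\end{lemma}

\begin{lemma}[Quantum Pinsker inequality; \cite{Watrous}, Chapter 5]\label{lem:pinsker}
Density matrices satisfy $\|\omega-\omega'\|_{\tr}^2\le2\tr\omega(\log\omega-\log\omega')$. Consequently, every martingale $(\omega_j)$ of $n\times n$ density matrices satisfies
\[
\sum_j\E\|\omega_j-\omega_{j-1}\|_{\tr}^2\le2\log n .
\]
\end{lemma}

The consequence holds because $\E\tr\omega_j(\log\omega_j-\log\omega_{j-1})$ is the expected decrease at step $j$ of the entropy $-\tr\omega\log\omega$, which takes values in $[0,\log n]$.

\section{Results}\label{sec:results}

\subsection{Results for random graphs}

\begin{theorem}[Concentration of the entire graph spectrum]\label{thm:graph}
Let $A\sim\mathbb G(n,P)$, where $P$ is arbitrary.
\begin{enumerate}
\item[(a)] For every $t>0$, with probability at least $1-e^{-t}$,
\[
\max_{1\le k\le n}|\lambda_k(A)-\E\lambda_k(A)|\le CL^{3/2}(t+L).
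\]
\item[(b)] Let $\mathcal L$ be the combinatorial Laplacian of the graph. For every $k$, $t>0$ and $\epsilon\in(0,1]$, with probability at least $1-2e^{-t}$,
\[
|\lambda_k(\mathcal L)-\E\lambda_k(\mathcal L)|\le(1+\epsilon)\sqrt{2\Delta t}+C_\epsilon L^{3/2}(t+L),
\]
where $C_\epsilon$ depends only on $\epsilon$.
\end{enumerate}
\end{theorem}

Part (a) covers outliers, bulk eigenvalues and eigenvalues at a phase transition alike, at every level of sparsity. It improves on the scale $\sqrt{\min\{k,n+1-k\}}$ of \cite{Meckes} for all but polylogarithmically many indices. The leading term in part (b) is the one in Bernstein's inequality for a single vertex degree.

\subsection{Results for matrix perturbation theory}
Theorem \ref{thm:graph} is a special case of the following result, in which the entries of the noise may be strongly dependent.

\begin{theorem}[Main theorem]\label{thm:main}
Let $X$ be an independent sum with parameters $(\sigma_*,R)$. For every $1\le k\le n$, $t>0$ and $\epsilon\in(0,1]$,
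\begin{equation}\label{eq:main}
\Prob\Big[|\lambda_k(X)-\E\lambda_k(X)|>(1+\epsilon)\sigma_*\sqrt{2t}+C_\epsilon RL^{3/2}(t+L)\Big]\le2e^{-t},
\end{equation}
where $C_\epsilon=C\epsilon^{-1}\log(3/\epsilon)$. Moreover,
\begin{equation}\label{eq:var}
\sqrt{\Var\lambda_k(X)}\le(1+\epsilon)\sigma_*+C\epsilon^{-1}RL^{5/2}.
\end{equation}
\end{theorem}

\begin{corollary}[Singular values]\label{cor:sv}
Let $M\in\R^{m\times n}$ be deterministic, and let $E$ be a sum of independent centered real $m\times n$ matrices of norm at most $R$. Then \eqref{eq:main} and \eqref{eq:var} hold for every singular value of $M+E$, with $L=\log(3(m+n))$ and $\sigma_*^2=\sup_{\|u\|=\|w\|=1}\Var\langle Eu,w\rangle$.
\end{corollary}

\begin{remark}[Unbounded summands]
Suppose only that the $Z_i$ have second moments and that the event $\Omega=\{\max_i\|Z_i\|\le R\}$ has probability $1-\delta>0$. Conditioning on $\Omega$ preserves independence and multiplies variances by at most $(1-\delta)^{-1}$. Thus the deviation bound in \eqref{eq:main} holds about the center $\E[\lambda_k(X)\mid\Omega]$, with parameters $(\sigma_*/\sqrt{1-\delta},2R)$ and failure probability $2e^{-t}+\delta$.
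\end{remark}

\begin{remark}[Method]\label{rem:method}
We replace $\lambda_k$ by a smooth function whose gradient is a density matrix, and we reveal the summands one at a time. The first-order terms produce $\sigma_*^2$. The second-order terms are controlled by the entropy of the conditional mean of the gradient, which is at most logarithmic in $n$. The difficulty lies in the third-order remainders. Each is small, but there may be polynomially many. Lemmas \ref{lem:signs} and \ref{lem:square} show that they are square summable, however the revealed summands have turned out. This lets us choose the order of revelation greedily at the cost of one logarithm.

Several ingredients have precedents. The smoothing is the chemical potential of Fermi--Dirac statistics. The entropy computation follows the martingale proof of the logarithmic Sobolev inequality \cite{CHL}, and telescoping of von Neumann entropy is familiar from quantum de Finetti theorems \cite{BH}. Lemma \ref{lem:signs} uses the conjugation argument of Combes and Thomas \cite{CT} on the discrete cube. It passes from $L^2$ to $L^p$ by taking powers, as Kosov \cite{Kosov} does for Markov--Bernstein inequalities.
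\end{remark}

\subsection{Two illustrative examples}

\begin{example}[A multilayer network with shared ties]\label{ex:layers}
Take $\ell$ layers of $m$ vertices each, so that $n=m\ell$, and draw a single latent graph from $\mathbb G(m,P)$. Each layer displays the latent edges that fall in a prescribed set of vertex pairs. The layers are joined by an arbitrary deterministic graph. One Bernoulli variable may then control $\ell$ edges.

The adjacency matrix is an independent sum with $R=1$. If a unit vector $u$ has blocks $u_1,\dots,u_\ell$, then layer $j$ contributes to $\langle Eu,u\rangle$ a term with standard deviation at most $\|u_j\|^2/\sqrt2$; see \eqref{eq:adj}. Hence $\sigma_*^2\le1/2$, and the conclusion of Theorem \ref{thm:graph}(a) holds unchanged.

For comparison, let $\ell=m$ and $P_{ab}\equiv1/2$, and let all edges be displayed. Then $\sigma$ and $v$ both have order $n^{1/4}$. Up to logarithms, the errors in Weyl's inequality and in \cite{BBvH} are $n^{1/4}$, and the error in \cite{BvH} is $n^{1/6}$. \hfill$\blacktriangle$
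\end{example}

\begin{example}[Sharpness]\label{ex:sharp}
(i) The coefficient of $\sigma_*\sqrt{2t}$ in \eqref{eq:main} cannot be taken below $1$. This follows from the case $n=1$ and the central limit theorem.

(ii) Some dependence on the dimension is necessary. Let $\xi_1,\dots,\xi_{m^2}$ be independent $\mathrm{Bernoulli}(1/m)$ variables. Let $X$ be diagonal, indexed by the subsets $S$ of size $2m$, with $X_{SS}=\sum_{i\in S}\xi_i$. Then $R\le1$, $\sigma_*^2\le2$ and $\log n\asymp m\log m$. But $\lambda_1(X)=\min\{\sum_i\xi_i,2m\}$ has variance of order $m\asymp\log n/\log\log n$.

(iii) Unlike \eqref{eq:gauss}, the theorem fails for general functions that are Lipschitz in the spectral norm. Let $E=\sum_{a=2}^nx_a(e_1e_a^\top+e_ae_1^\top)$ with independent uniform signs $x_a$, so that $\sigma_*=R=1$. The spectral distance between two realizations equals the Euclidean distance between their sign vectors. As in the classical example on the cube, the distance to the set of realizations with $\sum_ax_a\le0$ fluctuates on the scale $n^{1/4}$. \hfill$\blacktriangle$
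\end{example}

\begin{remark}[What remains open]
We do not determine the optimal power of $L$. Nor do we compute the centers $\E\lambda_k(X)$, which are in general far from $\lambda_k(M)$. In particular, we do not prove that they agree with their Gaussian counterparts to the precision of \eqref{eq:main}.
\end{remark}

\section{Applications to graph inference}\label{sec:app}

\subsection{Hypothesis testing with the entire spectrum}
Concentration about an unknown center suffices whenever a second graph is available, either from an earlier observation or from simulation under a null model. Define
\[
\mathcal D(A,A'):=\max_k|\lambda_k(A)-\lambda_k(A')|,\qquad
\delta(A,A'):=\max_k|\E\lambda_k(A)-\E\lambda_k(A')| .
\]
The statistic $\mathcal D$ is computable in polynomial time and requires no correspondence between the vertex sets.

\begin{proposition}\label{prop:test}
Let $A^{(1)},\dots,A^{(T)}$ be $n\times n$ matrices with an arbitrary joint distribution. Suppose that each is an independent sum with weak variance at most $s^2$ and summands bounded by $R$. For $\alpha\in(0,1)$, put
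\[
t:=\log(2nT/\alpha),\qquad b:=2s\sqrt{2t}+CRL^{3/2}(t+L).
\]
With probability at least $1-\alpha$, we have $|\mathcal D(A^{(j)},A^{(j')})-\delta(A^{(j)},A^{(j')})|\le2b$ for all $j,j'$.
\end{proposition}

For $T=2$, consider the hypothesis that the two graphs have the same law up to relabeling. The test that rejects when $\mathcal D>2b$ has level $\alpha$, and it has power at least $1-\alpha$ whenever $\delta>4b$. For independent edges, and for Example \ref{ex:layers}, we have $b=O(\log^{5/2}n)$ at any fixed level. No number of communities or embedding dimension has to be selected.

\subsection{Change-point detection}
Given a sequence of graphs, declare a change at time $j$ if $\mathcal D(A^{(j-1)},A^{(j)})>2b$. With probability at least $1-\alpha$, there is no false alarm, and every change with $\delta>4b$ is detected at the time it occurs. The baseline model may be unknown and of full rank, and the graphs may be dependent over time.

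In the chatter problem of \cite{CTP}, the baseline is an Erd\H os--R\'enyi graph with fixed edge probability $q$, and this probability rises to $q+\eta$ on a set of $m$ vertices. Before the change, $\E\lambda_1=nq+O(1)$ by \cite{FK}. After it, the Rayleigh quotient of the constant vector gives $\E\lambda_1\ge nq+m^2\eta/n-O(1)$. For $T$ at most polynomial in $n$, the rule therefore succeeds when $m^2\eta\gg n\log^{5/2}n$. Up to logarithms this is the range found in \cite{CTP} for the largest eigenvalue. Here the false alarm guarantee holds for every edge probability matrix.

\section{Appendix}\label{sec:appendix}
Sections \ref{sec:smooth}--\ref{sec:final} prove Theorem \ref{thm:main}. The index $k$ is fixed throughout, and $D^j$ denotes the $j$th derivative on the real vector space of Hermitian matrices.

\subsection{A smooth substitute for the eigenvalue}\label{sec:smooth}
Let $f(x)=(1+e^{-x})^{-1}$ and $g=f'$. For Hermitian $X$, define $F(X)$ as the unique real solution of
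\begin{equation}\label{eq:F}
\tr f(X-F(X))=k-\tfrac12 .
\end{equation}
The function $\mu\mapsto\tr f(X-\mu)$ is strictly decreasing. It exceeds $k-\frac12$ at $\mu=\lambda_k(X)-L$ and is below $k-\frac12$ at $\mu=\lambda_k(X)+L$. Hence
\begin{equation}\label{eq:approx}
|F(X)-\lambda_k(X)|\le L .
\end{equation}
By the implicit function theorem, $F$ is smooth, and
\[
DF(X)[Z]=\tr\rho(X)Z,\qquad \rho(X):=\frac{g(X-F(X))}{\tr g(X-F(X))}.
\]
Since $\rho(X)$ is a density matrix, $F$ is $1$-Lipschitz in the spectral norm.

For any matrix $Z$, define
\[
\cK_X(Z):=\int_0^\infty e^{-s}\,e^{-\ii sX}Ze^{\ii sX}\,ds .
\]
In an eigenbasis of $X$, the matrix $K=\cK_X(Z)$ has entries $Z_{ab}/(1+\ii(\lambda_a-\lambda_b))$. It is thus the unique solution of
\begin{equation}\label{eq:syl}
K+\ii[X,K]=Z .
\end{equation}
The map $\cK_X$ preserves Hermitian matrices, contracts the spectral and Frobenius norms, and commutes with left and right multiplication by functions of $X$. For Hermitian $Z$, put
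\[
Q(X,Z):=\big\|\cK_X(Z)\,\rho(X)^{1/2}\big\|_F^2 .
\]
This is a nonnegative quadratic form in $Z$, and $Q(X,Z)\le\|Z\|^2$.

\begin{lemma}\label{lem:smooth}
For Hermitian $X,Y,Z,Y_1,Y_2,Y_3$:
\begin{enumerate}
\item[(a)] $|DF(X)[Z]|\le Q(X,Z)^{1/2}$;
\item[(b)] $|D^2F(X)[Y,Z]|\le C\|Y\|\,Q(X,Z)^{1/2}$;
\item[(c)] $|D^3F(X)[Y_1,Y_2,Y_3]|\le C\big(\max_l\|Y_l\|\big)\sum_lQ(X,Y_l)$;
\item[(d)] if $\|Y\|\le1$, then $Q(X+Y,Z)\le C\big(Q(X,Z)+\|Z\|^2Q(X,Y)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a scalar to $X$ changes none of these quantities, so assume $F(X)=0$. Work in an eigenbasis $(e_a)$ of $X$. Write $K=\cK_X(Z)$, $Q(Z)=Q(X,Z)$, $g_a=g(\lambda_a)$ and $T=\sum_ag_a$, so that $TQ(Z)=\sum_ag_a\|Ke_a\|^2$.

For smooth $\psi$, the matrix $D\psi(X)[Z]$ has entries $\psi[\lambda_a,\lambda_b]Z_{ab}$, where $\psi[\cdot,\cdot]$ is the divided difference \cite[Theorem V.3.3]{Bhatia}. Since $|(\log g)'|\le1$,
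\begin{equation}\label{eq:dd}
|\psi[x,y]|\;|1+\ii(x-y)|\le C\big(\psi(x)+\psi(y)\big)\qquad\text{for }\psi=g\text{ and }\psi=\sqrt g .
\end{equation}

\emph{Part (a).} We have $\tr\rho Z=\tr\rho K$, and $(\tr\rho K)^2\le\tr\rho K^2=Q(Z)$. Note for later use that $Z^\circ:=Z-\tr\rho Z$ satisfies $\|Z^\circ\|\le2\|Z\|$ and $Q(Z^\circ)=Q(Z)-(\tr\rho Z)^2\le Q(Z)$.

\emph{Part (b).} Let $T_j$ be the $j$th derivative of $\tr f(\cdot)$ at $X$. By \eqref{eq:dd} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:T2}
|T_2[Y,Z]|\le C\sum_{a,b}(g_a+g_b)|Y_{ab}||K_{ab}|\le C\|Y\|\sum_ag_a\|Ke_a\|\le CT\|Y\|Q(Z)^{1/2}.
\end{equation}
Differentiating \eqref{eq:F} twice gives $T\,D^2F[Y,Z]=T_2[Y^\circ,Z^\circ]$, and (b) follows.

\emph{Part (c).} A third differentiation of \eqref{eq:F} gives
\[
T\,D^3F[Z,Z,Z]=T_3[Z^\circ,Z^\circ,Z^\circ]-3\,D^2F[Z,Z]\;T_2[I,Z^\circ].
\]
In view of (b), \eqref{eq:T2} and polarization, it suffices to prove
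\begin{equation}\label{eq:T3}
|T_3[Z,Z,Z]|\le CT\|Z\|Q(Z).
\end{equation}
Abbreviate $\psi=\psi(X)$, $\dot\psi=D\psi(X)[Z]$ and $\ddot\psi=D^2\psi(X)[Z,Z]$, so that $T_3[Z,Z,Z]=\tr Z\ddot g$. Each derivative of $g$ is bounded by a constant multiple of $g$. A smooth partition of unity therefore gives $g=\sum_{j\in\mathbb Z}g(j)\varphi_j$, where $\varphi_j$ is supported in $[j-1,j+1]$ and its derivatives of each order are bounded uniformly in $j$. The real cutoff functions below are chosen with the same uniformity.

Fix $j$. Let $\Pi_j$ be the spectral projection of $X$ onto $[j-3,j+3]$, and put $\kappa=\|K\Pi_j\|_F$. If $\psi$ is supported in this interval, then
\begin{equation}\label{eq:loc}
\|\dot\psi\|_F\le C\kappa,\qquad\|\dot\psi\|\le C\|Z\|,\qquad\|\ddot\psi\,\Pi_j\|_F\le C\|Z\|\kappa .
\end{equation}
For the first bound, $|\dot\psi_{ab}|\le C|K_{ab}|$, and this entry vanishes unless $\lambda_a$ or $\lambda_b$ lies in the interval. For the other two, let $U_s=e^{\ii sX}$. Then $\|\dot U_s\|\le|s|\|Z\|$, and the divided difference formula gives $\|\dot U_s\Pi_j\|_F\le(|s|+2)\kappa$. Duhamel's formula $\ddot U_s=2\ii\int_0^sU_{s-s'}Z\dot U_{s'}\,ds'$ then gives $\|\ddot U_s\Pi_j\|_F\le C(1+s^2)\|Z\|\kappa$. Fourier inversion completes the proof of \eqref{eq:loc}.

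If $\psi$ is supported in $[j-2,j+2]$, write $\psi=\psi\eta$ with a cutoff $\eta$ supported in $[j-3,j+3]$. Then $\ddot\psi=\ddot\psi\eta+2\dot\psi\dot\eta+\psi\ddot\eta$, so \eqref{eq:loc} improves to $\|\ddot\psi\|_F\le C\|Z\|\kappa$. Differentiating $[X,\psi(X)]=0$ twice gives $[\ddot\psi,X]=2[Z,\dot\psi]$. Hence, for any matrix $B$,
\begin{equation}\label{eq:move}
\big|\tr(B+\ii[X,B])\ddot\psi\big|=\big|\tr B(\ddot\psi+2\ii[Z,\dot\psi])\big|\le C\|B\|_F\|Z\|\kappa .
\end{equation}
Now let $\varphi=\varphi_j$ and write $\varphi=\varphi\zeta$ with a cutoff $\zeta$ supported in $[j-2,j+2]$. Then
\[
\tr Z\ddot\varphi=2\tr Z\dot\varphi\dot\zeta+\tr(\zeta Z)\ddot\varphi+\tr(Z\varphi)\ddot\zeta .
\]
The first term is at most $C\|Z\|\kappa^2$ in absolute value, by \eqref{eq:loc}. The same holds for the other two, by \eqref{eq:syl} and \eqref{eq:move} with $B=\zeta K$ and $B=K\varphi$. Finally, $\sum_jg(j)\|K\Pi_j\|_F^2\le C\sum_ag_a\|Ke_a\|^2=CTQ(Z)$. This proves \eqref{eq:T3}.

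\emph{Part (d).} Let dots now denote derivatives with respect to $X$ in the direction $Y$. Put $\Psi=\rho^{1/2}$ and $J=\cK_X(Y)$. The matrix $\Psi$ is $\sqrt g\,(X-F(X))$ divided by its Frobenius norm, so \eqref{eq:dd} gives
\[
\|\dot\Psi\|_F\le T^{-1/2}\big\|D\sqrt g\,(X)[Y^\circ]\big\|_F\le CQ(Y)^{1/2}.
\]
By \eqref{eq:syl}, $\dot K\Psi=-\ii\,\cK_X(YK\Psi-KY\Psi)$. Substituting $Y=J+\ii[X,J]$ and $\ii[X,K]=Z-K$, we find
\[
\cK_X(KY\Psi)=KJ\Psi-\cK_X\big((Z-K)J\Psi\big),
\]
whose Frobenius norm is at most $3\|Z\|Q(Y)^{1/2}$. Altogether, at every point $X$,
\[
\|\dot K\Psi+K\dot\Psi\|_F\le\|Y\|\,Q(X,Z)^{1/2}+C\|Z\|\,Q(X,Y)^{1/2}.
\]
Apply Gr\"onwall's inequality along $X+sY$, $0\le s\le1$. The case $Z=Y$ gives $Q(X+sY,Y)\le CQ(X,Y)$, and the general case then gives (d).
\end{proof}

\subsection{A weighted bound for random signs}
The direct bound on a sum of the quantities $Q(X,B_i)$ involves the matrix variance $\|\sum_iB_i^2\|$. The next lemma gives a different bound when the directions $B_i$ are themselves present in $X$ with random signs.

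\begin{lemma}\label{lem:signs}
Let $X=H+\sum_{i=1}^Nx_iB_i$, where $H$ and the $B_i$ are deterministic and Hermitian, $\|B_i\|\le1$, and $x$ is uniform on $\{\pm1\}^N$. Given weights $0\le w_i\le b$, put
\[
\Lambda:=\sup_{\|u\|=1}\sum_iw_i|\langle B_iu,u\rangle|=\max_{-w_i\le c_i\le w_i}\Big\|\sum_ic_iB_i\Big\| .
\]
Then, for every $p\ge L$,
\[
\Big\|\sum_iw_iQ(X,B_i)\Big\|_{L^p}\le Cp\,(\Lambda+bL).
\]
\end{lemma}

\begin{proof}
By homogeneity in the weights, assume $b=1$. For a matrix-valued function $V$ on the cube, let $V^i$ be obtained by flipping $x_i$, and let $\partial_iV=(V-V^i)/2$. For $s\ge0$, put
\[
U_s=e^{\ii sX},\qquad W_s=\sum_iw_i(\partial_iU_s)^*(\partial_iU_s).
\]

\emph{Step 1: reduction to $W_s$.} The matrix $\widehat K=\int_0^\infty e^{-s}(U_s^i)^*B_iU_s\,ds$ solves $\widehat K+\ii(X^i\widehat K-\widehat KX)=B_i$. Since $X-X^i=2x_iB_i$, comparison with \eqref{eq:syl} shows that
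\[
\cK_X(B_i)=\widehat K-2\ii x_i\,\cK_X(B_i\widehat K).
\]
Thus $Q(X,B_i)\le9\|\widehat K\rho^{1/2}\|_F^2$. The derivative of $(U_s^i)^*U_s$ in $s$ is $2\ii x_i(U_s^i)^*B_iU_s$, so integration by parts gives $\ii x_i\widehat K=\int_0^\infty e^{-s}(U_s^i)^*\,\partial_iU_s\,ds$. Consequently,
\begin{equation}\label{eq:QW}
\sum_iw_iQ(X,B_i)\le9\int_0^\infty e^{-s}\tr(\rho W_s)\,ds\le9\int_0^\infty e^{-s}\|W_s\|\,ds .
\end{equation}
Fix $s$, and write $U=U_s$ and $W=W_s$.

\emph{Step 2: conjugation.} Let $\mathcal H$ be the Hilbert space of matrix-valued functions on the cube with $\|V\|_{\mathcal H}^2=\E\|V\|_F^2$. The $\partial_i$ are commuting orthogonal projections on $\mathcal H$. Put $\cN=\sum_iw_i\partial_i$. A function $V$ also acts on $\mathcal H$ by left multiplication, and we define
\[
\tn V:=\|e^{\cN}Ve^{-\cN}\|_{\mathcal H\to\mathcal H}.
\]
This norm is submultiplicative. It satisfies $\tn{V^i}=\tn V$, because the flip $1-2\partial_i$ is unitary and commutes with $\cN$. For constant $V$ it equals $\|V\|$.

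In the basis $(1,x_i)$ of functions of the $i$th coordinate,
\[
e^{\cN}x_ie^{-\cN}=\begin{pmatrix}0&e^{-w_i}\\e^{w_i}&0\end{pmatrix}=\cosh(w_i)\,x_i+\ii\sinh(w_i)\,J_i,\qquad J_i:=\begin{pmatrix}0&\ii\\-\ii&0\end{pmatrix}.
\]
Hence $e^{\cN}Xe^{-\cN}=S+\ii S'$, where $S$ is self-adjoint and $S'=\sum_i\sinh(w_i)B_i\otimes J_i$. The $J_i$ are commuting self-adjoint involutions. Diagonalizing them simultaneously shows that $\|S'\|\le2\Lambda$. Since $\|e^{\ii s'(S+\ii S')}\|\le e^{|s'|\|S'\|}$, we obtain $\tn{e^{\ii s'X}}\le e^{2|s'|\Lambda}$ for all real $s'$.

By Duhamel's formula, $\partial_iU=\ii x_i\int_0^sU^i_{s-s'}B_iU_{s'}\,ds'$, and the factor $x_i$ cancels in $W$. Therefore $\tn W\le s^2e^{4s\Lambda}\sum_iw_i\|B_i\|$. Summing over the real and imaginary parts of the entries gives $\sum_iw_i\|B_i\|\le2n^2\Lambda$. We conclude that
\begin{equation}\label{eq:Gamma}
\max\{\tn U,\tn W\}\le e^\Gamma,\qquad\Gamma:=4(1+s)(\Lambda+L).
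\end{equation}

\emph{Step 3: testing on powers of $W$.} The product rule $\partial_i(UV)=(\partial_iU)V+U^i\partial_iV$ and the unitarity of $U^i$ give
\begin{equation}\label{eq:form}
\langle V,WV\rangle_{\mathcal H}\le2\langle UV,\cN(UV)\rangle_{\mathcal H}+2\langle V,\cN V\rangle_{\mathcal H}\qquad(V\in\mathcal H).
\end{equation}
Take $V=W^d$ with $d=\lceil p/2\rceil$. If $\|V\|_{\mathcal H}<1$, then $\|\,\|W\|\,\|_{L^p}\le1$. Suppose therefore that $\|V\|_{\mathcal H}\ge1$.

The constant function $I$ has norm $\sqrt n$ and satisfies $\cN I=0$. So by \eqref{eq:Gamma}, both $e^{\cN}V$ and $e^{\cN}(UV)$ have norm at most $\sqrt n\,e^{(d+1)\Gamma}$. Jensen's inequality for the spectral measure of $\cN$ gives
\[
\frac{\langle V,\cN V\rangle_{\mathcal H}}{\|V\|_{\mathcal H}^2}\le\log\frac{\|e^{\cN}V\|_{\mathcal H}}{\|V\|_{\mathcal H}}\le Cd\,\Gamma .
\]
The same bound holds for $UV$, which has the same norm as $V$. Thus \eqref{eq:form} yields $\E\tr W^{2d+1}\le Cd\,\Gamma\;\E\tr W^{2d}$. By H\"older's inequality, $(n^{-1}\E\tr W^{2d})^{1/(2d)}\le Cd\,\Gamma$. Since $2d\ge p\ge L$, in both cases
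\[
\big\|\,\|W_s\|\,\big\|_{L^p}\le Cp(1+s)(\Lambda+L).
\]
Insert this in \eqref{eq:QW} and use Minkowski's inequality.
\end{proof}

\subsection{Revealing one summand under a tilted measure}\label{sec:one}
Fix $p\ge L$ and $\epsilon\in(0,1]$. In this section and the next, $X=M+\sum_iZ_i$ is an independent sum with
\begin{equation}\label{eq:r}
\|Z_i\|\le r:=\frac{c_0\epsilon}{p\sqrt L}.
\end{equation}
Here $c_0\in(0,1)$ is a sufficiently small universal constant, and the constants $C$ in these two sections do not depend on it. Let $\chi\in C^3(\R)$ and $\theta\in\R$ satisfy
\begin{equation}\label{eq:chi}
0\le\chi'\le1,\qquad|\chi''|,|\chi'''|\le100,\qquad|\theta|\le p,\qquad|\theta|\sup|\chi|\le2p .
\end{equation}
In particular, $|\theta|r\le c_0\epsilon$. Define
\[
G:=\chi\circ F,\qquad\Phi:=e^{\theta G},\qquad\omega(X):=\chi'(F(X))\,\rho(X),\qquad
\tE[\,\cdot\,]:=\frac{\E[\Phi(X)\;\cdot\;]}{\E\Phi(X)} .
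\]
The function $G$ is $1$-Lipschitz, with gradient $\omega$. The tilted measure has density at most $e^{4p}$, so H\"older's inequality gives
\begin{equation}\label{eq:holder}
\tE|Y|\le e^4\|Y\|_{L^p}
\end{equation}
for every random variable $Y$.

Put $X_{-i}=X-Z_i$. For deterministic Hermitian $z$, let
\[
m_i(z):=\frac{\E\Phi(X_{-i}+z)}{\E\Phi(X)},\qquad
\pi_i(z):=\frac{\E[\Phi(X_{-i})\,Q(X_{-i},z)]}{\E\Phi(X)} .
\]
Thus $m_i$ is the density of the tilted law of $Z_i$ with respect to its original law. The function $\pi_i$ is a deterministic nonnegative quadratic form with $\pi_i(z)\le e\|z\|^2$. Define nonnegative numbers $\alpha_i,\beta_i,\gamma_i$ by
\[
\alpha_i^2:=\E\,\pi_i(Z_i)^2,\qquad
\beta_i^2:=\tE\big\|\tE[\omega(X)\mid Z_i]-\tE\omega(X)\big\|_{\tr}^2,\qquad
\gamma_i^2:=\tE\,q_i(\rho(X)).
\]

\begin{lemma}[Square summability of the remainders]\label{lem:square}
For a universal constant $C_1\ge1$,
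\[
\sum_i\alpha_i^2\le\Xi:=C_1p^2(\sigma_*^2+pr^2).
\]
\end{lemma}

\begin{proof}
Let $(Z_i')$ be an independent copy of $(Z_i)$. Put
\[
B_i=\tfrac12(Z_i-Z_i'),\qquad w_i=\pi_i(B_i)\le er^2,\qquad\Sigma=\sum_i\E w_i^2 .
\]
The function $\pi_i^2$ is convex and $Z_i'$ is centered, so $\alpha_i^2\le\E\,\pi_i(2B_i)^2=16\,\E w_i^2$. It suffices to bound $\Sigma$.

Two applications of Lemma \ref{lem:smooth}(d) give
\[
Q(X_{-i},B_i)\le CQ(X,B_i)+Cr^2Q(X,Z_i)\le CQ(X,B_i)+Cr^2Q(X_{-i},Z_i).
\]
Multiply by $w_i\Phi(X_{-i})/\E\Phi(X)$, take expectations, and sum over $i$. Since $X_{-i}$ is independent of $(Z_i,Z_i')$ and $\Phi(X_{-i})\le e\,\Phi(X)$, this gives
\[
\Sigma\le C\,\tE\sum_iw_iQ(X,B_i)+Cr^2\sum_i\E[w_i\pi_i(Z_i)].
\]
The last sum is at most $4\Sigma$, so for small $c_0$ that term can be absorbed on the left.

Swapping $Z_i$ and $Z_i'$ according to independent signs $x_i$ preserves their joint law. It changes $B_i$ only in sign, leaves $w_i$ unchanged, and turns $X$ into $M+\frac12\sum_i(Z_i+Z_i')+\sum_ix_iB_i$. We may therefore apply Lemma \ref{lem:signs} conditionally on the pairs $(Z_i,Z_i')$. Together with \eqref{eq:holder}, it yields
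\[
\Sigma\le Cp\big(\|\Lambda\|_{L^p}+r^2L\big),\qquad\Lambda=\sup_{\|u\|=1}\sum_i|\langle w_iB_iu,u\rangle| .
\]
The matrices $Y_i=w_iB_i$ are independent and symmetrically distributed, with $\|Y_i\|\le er^3$ and $\|\sum_i\E Y_i^2\|\le r^2\Sigma$. By Cauchy--Schwarz, $\sum_i\E|\langle Y_iu,u\rangle|\le\sigma_*\sqrt\Sigma$ for every unit vector $u$. Lemmas \ref{lem:bern} and \ref{lem:contr} now give
\[
\|\Lambda\|_{L^p}\le C(\sigma_*+r\sqrt p)\sqrt\Sigma+Cpr^3 .
\]
Hence $\Sigma\le Cp(\sigma_*+r\sqrt p)\sqrt\Sigma+Cp^2r^2$, which proves the lemma.
\end{proof}

\begin{lemma}[Entropy of one summand]\label{lem:step}
For each $i$,
\[
\big(2\,\E[m_i(Z_i)\log m_i(Z_i)]\big)^{1/2}\le|\theta|\Big((1+C|\theta|r)\gamma_i+Cr\beta_i+Cr\alpha_i\Big).
\]
\end{lemma}

\begin{proof}
We first bound the third derivative of $\Phi$. Fix deterministic Hermitian $z,z'$ of norm at most $r$, and put
\[
\cQ=Q(X_{-i},z)+Q(X_{-i},z')+Q(X_{-i},Z_i),\qquad y=|\tr\rho(X)z|+|\tr\rho(X)z'| .
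\]
Then $\cQ\le3r^2$ and $y\le2r$. Consider points in the convex hull of $X_{-i}$, $X_{-i}+z$, $X_{-i}+z'$ and $X$, and directions taken from $\{z,z',Z_i\}$. By Lemma \ref{lem:smooth}(d), $Q$ is at most $C\cQ$ at all such points and directions. Parts (a)--(c) and the chain rule then show that the second derivatives of $G$ are bounded by $Cr\sqrt\cQ$ and the third derivatives by $Cr\cQ$.

Integrating the second derivative from the point $X$ shows that the first derivatives of $G$ in the directions $z,z'$ are bounded by $y+Cr\sqrt\cQ$. Thus, for $0\le s\le1$,
\begin{align*}
\big|D^3\Phi(X_{-i}+sz')[z,z',z']\big|
&\le C|\theta|\Phi(X)\Big(r\cQ+|\theta|(y+r\sqrt\cQ)\,r\sqrt\cQ+\theta^2(y+r\sqrt\cQ)^3\Big)\\
&\le C|\theta|r\,\Phi(X)\,(\cQ+|\theta|y),
\end{align*}
where we used $|\theta|r\le1$. Write $m=m_i$, $\ell(z)=\tE|\tr\rho(X)z|$ and $h=\pi_i+|\theta|\ell$. Taking expectations,
\begin{equation}\label{eq:D3m}
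\big|D^3m(sz')[z,z',z']\big|\le C|\theta|r\big(h(z)+h(z')+\E h(Z_i)\big).
\end{equation}
By Jensen's inequality, $\|\ell(Z_i)\|_{L^2}\le\gamma_i$, and so $\|h(Z_i)\|_{L^2}\le\alpha_i+|\theta|\gamma_i$.

By \eqref{eq:D3m}, the following two relations hold up to errors bounded by $C|\theta|r(h(z)+\E h(Z_i))$:
\[
m(z)-m(0)\approx\tfrac12\big(Dm(z)[z]+Dm(0)[z]\big),\qquad Dm(0)[z]\approx\E\,Dm(Z_i)[z].
\]
The first is the trapezoid rule. The second is Taylor's formula, whose linear term vanishes because $\E Z_i=0$.

Let $\omega_z=\tE[\omega(X)\mid Z_i=z]$ and $\bar\omega=\tE\omega(X)$. The gradient of $m$ at $z$ is $\theta m(z)\omega_z$, and its mean over the original law of $Z_i$ is $\theta\bar\omega$. Therefore, with an error of the same form,
\[
m(z)-m(0)\approx\theta\,\frac{1+m(z)}2\,\tr\bar\omega z+\theta\,\frac{m(z)}2\,\tr(\omega_z-\bar\omega)z .
\]
We have $|\tr\bar\omega z|\le\ell(z)$ and $e^{-2|\theta|r}\le m(z)\le e^{2|\theta|r}$. Also, $\beta_i^2=\E[m(Z_i)\|\omega_{Z_i}-\bar\omega\|_{\tr}^2]$. Hence
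\[
\sqrt{\Var m(Z_i)}\le\|m(Z_i)-m(0)\|_{L^2}\le|\theta|\big((1+C|\theta|r)\gamma_i+Cr\beta_i+Cr\alpha_i\big).
\]
Finally, $\E m(Z_i)=1$, so Taylor's formula for $x\log x$ at $x=1$ gives $2\,\E[m(Z_i)\log m(Z_i)]\le e^{2|\theta|r}\Var m(Z_i)$.
\end{proof}

\subsection{Revealing the summands in a greedy order}

\begin{proposition}\label{prop:mgf}
Assume \eqref{eq:r} and \eqref{eq:chi}, and put $\tau:=(1+\epsilon)\sigma_*+p^{-1/2}$. Then
\[
\log\E\,e^{\theta(G(X)-\E G(X))}\le\theta^2\tau^2/2 .
\]
\end{proposition}

\begin{proof}
Let $a_i=\E\|Z_i\|^2$, and discard any summand with $a_i=0$. We reveal the summands in an adaptive order $i_1,\dots,i_N$. Let $\mathcal F_j$ be the $\sigma$-field generated by the first $j$ steps.

Given $\mathcal F_{j-1}$, the summands in the unrevealed set $S_j$ are independent with their original laws. Absorbing the revealed ones into $M$ gives an independent sum with weak variance at most $\sigma_*^2$. Its tilted law is the conditional tilted law of the original sum. Section \ref{sec:one} applies to this conditional sum and defines numbers $\alpha_i,\beta_i,\gamma_i$ for $i\in S_j$. Choose $i_j$ to be the first index in $S_j$ that minimizes $\alpha_i^2/a_i$. Denote its three numbers by $\alpha_{(j)},\beta_{(j)},\gamma_{(j)}$. We bound their square sums in turn.

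Since $i_j$ is $\mathcal F_{j-1}$-measurable and each index is used exactly once, \eqref{eq:q} gives
\begin{equation}\label{eq:sum1}
\tE\sum_j\gamma_{(j)}^2=\tE\sum_jq_{i_j}(\rho(X))=\tE\sum_iq_i(\rho(X))\le\sigma_*^2 .
\end{equation}

Next, let $\omega_j=\tE[\omega(X)\mid\mathcal F_j]$. The matrices $\omega_j\oplus(1-\tr\omega_j)$ form a martingale of density matrices under the tilted law. By Lemma \ref{lem:pinsker},
\begin{equation}\label{eq:sum2}
\tE\sum_j\beta_{(j)}^2=\tE\sum_j\|\omega_j-\omega_{j-1}\|_{\tr}^2\le2L .
\end{equation}

Finally, put $s_j=\sum_{i\in S_j}a_i$ and $s_{N+1}=0$. Lemma \ref{lem:square} and the choice of $i_j$ give $\alpha_{(j)}^2\le a_{i_j}\Xi/s_j$. We also have $\alpha_{(j)}^2\le e^2r^2a_{i_j}\le a_{i_j}$. Now $a_{i_j}=s_j-s_{j+1}$, and $s_1\le2n^2\sigma_*^2\le2n^2\Xi$ by \eqref{eq:q}. So on every outcome,
\begin{equation}\label{eq:sum3}
\sum_j\alpha_{(j)}^2\le\int_0^{s_1}\min\{1,\Xi/s\}\,ds\le\Xi\big(1+\log(2n^2)\big)\le CL\,\Xi .
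\end{equation}

Let $\mathrm{KL}=\tE\log(\Phi(X)/\E\Phi(X))$. The tilted density is the product over $j$ of the conditional densities $m_{i_j}(Z_{i_j})$. Hence $\mathrm{KL}$ is the tilted expectation of the sum of the one-step entropies bounded in Lemma \ref{lem:step}. By Minkowski's inequality and \eqref{eq:sum1}--\eqref{eq:sum3},
\[
\sqrt{2\,\mathrm{KL}}\le|\theta|\Big((1+C|\theta|r)\sigma_*+Cr\sqrt L+Crp\sqrt L\,(\sigma_*+r\sqrt p)\Big).
\]
Recall that $|\theta|r\le rp\sqrt L=c_0\epsilon$ and $r\sqrt L\le r\sqrt p\le c_0p^{-1/2}$. For small $c_0$, the right-hand side is therefore at most $|\theta|\tau$.

We finish with Herbst's argument. For $\psi(\theta)=\log\E e^{\theta G(X)}$, we have $\mathrm{KL}=\theta\psi'(\theta)-\psi(\theta)$, so $(\psi(\theta)/\theta)'\le\tau^2/2$. Condition \eqref{eq:chi} is preserved when $|\theta|$ decreases. Integration from $0$ to $\theta$ gives the claim.
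\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:final}
\begin{proof}
Assume $R>0$. Given $p\ge L$, multiply $X$ by $r/R$, so that \eqref{eq:r} holds. Until the scaling is undone, $X$ and $\sigma_*$ refer to the rescaled matrix. Write $F=F(X)$ and $G=G(X)$.

For $u>0$, choose an odd $C^3$ function $\chi_u$ that equals the identity on $[-u,u]$, satisfies $|\chi_u|\le u+1$, and obeys the derivative bounds in \eqref{eq:chi}. The variable $F$ is bounded. Taking $\chi=\chi_u$ with $u\ge\sup|F|$, and letting $\theta\to0$ in Proposition \ref{prop:mgf}, we obtain
\begin{equation}\label{eq:varF}
\Var F\le\tau^2 .
\end{equation}
By \eqref{eq:approx}, the standard deviation of $\lambda_k(X)$ is at most $(1+\epsilon)\sigma_*+2L$. Take $p=L$ and multiply by $R/r=RL^{3/2}/(c_0\epsilon)$. This proves \eqref{eq:var}.

For \eqref{eq:main} we may assume $t\ge1/2$, since otherwise $2e^{-t}>1$. Take
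\[
p=L+2t+8\log(3/\epsilon),\qquad u=\tau\sqrt p .
\]
By the intermediate value theorem, there is $x_0$ with $\E\chi_u(F-x_0)=0$. Let $\chi=\chi_u(\,\cdot-x_0)$, so that $\E G=0$. Since $\tau\ge p^{-1/2}$, condition \eqref{eq:chi} holds for all $|\theta|\le\sqrt p/\tau$. Proposition \ref{prop:mgf} and Chernoff's bound with $\theta=\pm\sqrt{2s}/\tau$ give
\begin{equation}\label{eq:tail}
\Prob\big[|F-x_0|>\tau\sqrt{2s}\,\big]\le\Prob\big[|G|\ge\tau\sqrt{2s}\,\big]\le2e^{-s},\qquad0<s\le p/2 .
\end{equation}

It remains to compare $x_0$ with the mean. Put $\delta=|\E F-x_0|=|\E(F-x_0-G)|$. By Cauchy--Schwarz, \eqref{eq:varF}, and \eqref{eq:tail} with $s=p/2$,
\[
\delta\le\E\big[|F-x_0|\,\mathbf 1\{|F-x_0|>u\}\big]\le(\tau+\delta)\sqrt2\,e^{-p/4}\le(\tau+\delta)\epsilon/2 .
\]
Hence $\delta\le\epsilon\tau\le\epsilon\tau\sqrt{2t}$. By \eqref{eq:approx} and \eqref{eq:tail} with $s=t$, with probability at least $1-2e^{-t}$,
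\[
|\lambda_k(X)-\E\lambda_k(X)|\le(1+\epsilon)\tau\sqrt{2t}+2L\le(1+3\epsilon)\sigma_*\sqrt{2t}+4L .
\]
Multiply by $R/r=Rp\sqrt L/(c_0\epsilon)$, and note that $p\le C\log(3/\epsilon)(t+L)$. Replacing $\epsilon$ by $\epsilon/3$ proves \eqref{eq:main}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}}
\begin{proof}
Use one summand for each pair $a\le b$, and put $v_{ab}=P_{ab}(1-P_{ab})\le1/4$. For the adjacency matrix we may take $R=1$, and every real unit vector $u$ satisfies
\begin{equation}\label{eq:adj}
\Var\langle Au,u\rangle=4\sum_{a<b}v_{ab}u_a^2u_b^2+\sum_av_{aa}u_a^4\le\tfrac12 .
\end{equation}
Part (a) follows from Theorem \ref{thm:main}, with $t+\log(2n)$ in place of $t$, and a union bound over $k$.

For $\mathcal L=\sum_{a<b}A_{ab}(e_a-e_b)(e_a-e_b)^\top$ we may take $R=2$. Expanding the fourth power and using Cauchy--Schwarz,
\[
\Var\langle\mathcal Lu,u\rangle=\sum_{a<b}v_{ab}(u_a-u_b)^4\le\sum_{a\ne b}v_{ab}\big(u_a^4+4|u_a|^3|u_b|+3u_a^2u_b^2\big)\le\Delta+4\sqrt\Delta+3 .
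\]
Thus $\sigma_*\le\sqrt\Delta+2$, and part (b) follows.
\end{proof}

\subsection{Proofs of Corollary \ref{cor:sv} and Proposition \ref{prop:test}}
\begin{proof}[Proof of Corollary \ref{cor:sv}]
The Hermitian dilation $Y\mapsto\left(\begin{smallmatrix}0&Y\\Y^\top&0\end{smallmatrix}\right)$ is linear and preserves the spectral norm. Its $\min\{m,n\}$ largest eigenvalues are the singular values of $Y$. Its quadratic form at a unit vector $(w,u)$ equals $2\langle Yu,w\rangle$, and $2\|u\|\|w\|\le1$. So the dilation of $E$ has the stated weak variance, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:test}]
Apply Theorem \ref{thm:main} with $\epsilon=1$ and take a union bound. With probability at least $1-\alpha$, all $nT$ eigenvalues lie within $b$ of their means. The triangle inequality finishes the proof.
\end{proof}

\end{document}
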